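\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Regularity at degenerate Killing horizons]{Regularity of Einstein--Maxwell fields at degenerate Killing horizons}
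\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth solutions of the Einstein--Maxwell equations near a degenerate (extremal) Killing horizon with compact cross-section, in any dimension at least four and with any cosmological constant. Suppose that the near-horizon geometry is of $AdS_2$ or $dS_2$ type. We prove that the solution is real-analytic across the horizon if the horizon does not rotate, or if its rotation is generated by a symmetry of the spacetime. The assumption on the near-horizon geometry cannot be dropped. For a nonpositive cosmological constant it can fail only when the cross-section is Ricci-flat.
\end{abstract}

\maketitle

\section{Introduction}

Whether a stationary solution of the Einstein equations has to be real-analytic is a basic regularity problem in the theory of black holes. Analyticity across the horizon is a hypothesis of Hawking's rigidity theorem and of many later uniqueness results; see the survey \cite{CCH}. Where the Killing field is timelike, the reduced equations are elliptic, and analyticity was proved by M\"uller zum Hagen \cite{MzH} in vacuum and by Tod \cite{Tod} in the presence of a Maxwell field. Ellipticity is lost on a horizon, and the absence of a general proof of analyticity there is pointed out in \cite{Tod}.

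For {\em nondegenerate} horizons, Chru\'sciel \cite{Ch} showed that static vacuum metrics are analytic up to the horizon, and across it in the bifurcate case. Analyticity of mode solutions of linear wave equations at nondegenerate horizons is due to Galkowski--Zworski \cite{GZ} and Petersen--Vasy \cite{PV}. These arguments need a nonzero surface gravity.

The horizons of extremal black holes are {\em degenerate}, and they behave differently. Many of them have only finite differentiability \cite{CR,HKS}. Analyticity therefore appears as an assumption in the rigidity theorem of Hollands--Ishibashi \cite{HI} and in the uniqueness theorems of Katona--Lucietti \cite{KL} and Katona \cite{Ka}. The closest work in the smooth category is that of Zhou \cite{Zh}. Its first version shows that a smooth vacuum metric is determined by its Taylor series on a degenerate horizon, under a hyperbolicity condition which forces the cosmological constant to be positive. It also gives an extension to four-dimensional Einstein--Maxwell theory, and a revised version deals with finite determination. The hyperbolicity condition fails for the extremal Kerr and Reissner--Nordstr\"om horizons. For these, to our knowledge, neither analyticity nor determination by the Taylor series has been established.

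This leaves the question whether a degenerate horizon can be $C^\infty$ without being analytic. We show that it cannot, for a class of horizons which includes the static and the stationary axisymmetric ones, apart from explicit borderline cases.

\smallskip

Let us fix the setting. Throughout, $(M,g)$ is a $C^\infty$ Lorentzian manifold of dimension $n+2\geq4$, and $\cF$ is a $C^\infty$ two-form, possibly zero, such that
\begin{equation}\label{EM}
\Ric_{ab}=\Lambda g_{ab}+2\cF_{ac}\cF_b{}^c-\tfrac1n\cF_{cd}\cF^{cd}g_{ab},\qquad d\cF=0,\qquad\nabla^a\cF_{ab}=0
\end{equation}
for some $\Lambda\in\R$. We are given a Killing field $K$ preserving $\cF$ and a {\em degenerate Killing horizon} $\cH$ of $K$. This is a null hypersurface on which $K$ is normal and nowhere zero, and $d(g(K,K))=0$. We always assume that $\cH$ has a closed connected cross-section $S$, transverse to $K$ and meeting each generator once. In Gaussian null coordinates near $S$ (see \cite{MI,KuL}) we have $K=\pa_v$, $\cH=\{r=0\}$ and
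\begin{equation}\label{GNC}
g=2\,dv\left(dr+r\,h_i(r,x)\,dx^i+\tfrac12r^2F(r,x)\,dv\right)+\gamma_{ij}(r,x)\,dx^idx^j.
\end{equation}
We write $\gamma,h,F$ for the values at $r=0$, which are a metric, a one-form and a function on $S$. Up to a constant factor, there is a unique function $\Gamma>0$ on $S$ for which the vector field $Z$ below is divergence-free \cite{DL}. We put
\begin{equation}\label{ZA}
Z^\flat=\Gamma h+d\Gamma,\qquad A=\Gamma F-\Gamma^{-1}|Z|^2_\gamma.
\end{equation}
By theorems of Dunajski--Lucietti \cite{DL} and Colling \cite{Co}, $Z$ is a Killing field of $\gamma$ and $A$ is a constant. The horizon is {\em non-rotating} if $Z=0$. Its near-horizon geometry fibers over $AdS_2$, $\R^{1,1}$ or $dS_2$ when $A<0$, $A=0$ or $A>0$, respectively.

By a {\em symmetry} we mean a Killing field $Y$, defined near $S$, which preserves $\cF$, commutes with $K$ and is tangent to $\cH$. It projects along the generators to a vector field $\bar Y$ on $S$. We allow $Y=0$.

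\begin{definition}\label{adm}
The horizon $\cH$ is {\em admissible} if either $A>0$, or $A<0$ and there is a symmetry $Y$ such that
\begin{equation}\label{angle}
|Z-\bar Y|_\gamma<\sqrt{|A|\,\Gamma}\,\sin\frac{\pi}{2n+2}\quad\text{on }S.
\end{equation}
\end{definition}

Three comments explain the scope of this condition.

\begin{itemize}
\item If $\Lambda\leq0$, then $A<0$ unless $\Lambda=0$, $h=0$ and $\gamma$ is Ricci-flat (Lemma~\ref{sign}).
\item Condition \eqref{angle} holds if $\cH$ is non-rotating, and more generally if $Z$ is induced by a symmetry.
\item Slowly rotating horizons need no symmetry besides $K$. For the horizon data of an extremal Kerr--Newman black hole of mass $m$ and rotation parameter $a$, condition \eqref{angle} with $Y=0$ reads $|a|<m/4$.
\end{itemize}

Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g,\cF)$ be a $C^\infty$ solution of \eqref{EM} with an admissible degenerate Killing horizon $\cH$. Then a two-sided neighborhood of $\cH$ has a real-analytic atlas, compatible with the smooth structure, in which $g$ and $\cF$ are analytic.
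\end{theorem}

We single out the two cases of most interest. The first is a degenerate counterpart of Chru\'sciel's theorem.

\begin{theorem}\label{static}
Assume that $K$ is hypersurface-orthogonal and that $g(K,K)$ vanishes to exactly second order at some point of $\cH$. Then $g$ and $\cF$ are analytic near $\cH$.
\end{theorem}

\begin{theorem}\label{axi}
Assume that $A\neq0$, that $S$ is not a torus, and that there are $n-1$ commuting symmetries whose projections to $S$ are linearly independent over $\R$. Then $g$ and $\cF$ are analytic near $\cH$.

In particular, this holds if $\dim M=4$, $\Lambda\leq0$, $S$ is a sphere, and some symmetry is not everywhere tangent to the generators of $\cH$.
\end{theorem}

In the last statement the symmetry can be an axial Killing field, or the stationary Killing field of a rotating black hole. We also obtain the convergence of the near-horizon expansion.

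\begin{theorem}\label{conv}
Let $\cH$ be admissible. In the Gaussian null coordinates of any smooth cross-section $S$, the Taylor series in $r$ of $g$ and $\cF$ converge to $g$ and $\cF$ near $S$. Hence two smooth solutions with admissible horizons and the same Taylor series coincide near $S$, on both sides of the horizon.
\end{theorem}

\begin{remark}
Katona \cite{Ka} proved that an analytic solution with the horizon data of an extremal Reissner--Nordstr\"om--de Sitter black hole is locally that black hole or its near-horizon geometry, if $\Lambda|S|\geq2\pi$ and for generic areas with $\Lambda|S|<2\pi$. These data have $h=0$ and $F=2\Lambda-4\pi/|S|$. By Theorem~\ref{main}, the same conclusion holds near the horizon for smooth solutions when $\Lambda|S|\neq2\pi$. The range $\Lambda|S|>2\pi$ was obtained in \cite{Zh}.
\end{remark}

\begin{remark}
Theorem~\ref{main} is false for $A=0$, as plane waves show (Example~\ref{wave}). We do not settle the case where $A<0$ and no symmetry satisfies \eqref{angle}.
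\end{remark}

For the proof we write the field equations, along a family of geodesics crossing $\cH$, as a nonlinear system of Fuchsian type. If $A>0$, the system is hyperbolic. Its formal solutions converge and its flat solutions vanish, as in the regularity theorem for Briot--Bouquet equations in \cite[Section~5]{EKL}.

The main case is $A<0$, where the system is elliptic. The $j$-th Taylor coefficient now solves an equation modeled on $(\Delta+j^2)y_j=f_j$, so there are resonances and small divisors. We avoid them by working with the solution itself. We continue it holomorphically in $t=-\log r$ to a wide sector and prove that the continuation has period $2\pi i$. Resolvent bounds of finite order, combined with the Phragm\'en--Lindel\"of principle, are a classical tool for linear problems \cite{AN}. Analytic regularity for linear elliptic equations with a conic singularity is due to Baouendi--Sj\"ostrand \cite{BS1,BS2}. Finally, we vary the geodesics to pass from analyticity in one variable to analyticity of the spacetime.

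\section{Preliminaries}

\subsection{Degenerate Killing horizons}
The metric $\gamma$ is induced by $g$, and $\nabla_XK=-\frac12h(X)K$ for $X$ tangent to $\cH$. Thus $\gamma$ and $h$ are defined invariantly on the space of generators, which we identify with $S$. If $Y$ is a symmetry, the flow of $\bar Y$ preserves $\gamma$ and $h$. It therefore takes $\Gamma$ to a constant multiple of $\Gamma$ with the same maximum. Hence
\begin{equation}\label{Yinv}
\Lie_{\bar Y}\gamma=0,\qquad\bar Y\Gamma=0,\qquad[\bar Y,Z]=0.
\end{equation}

The Raychaudhuri equation gives $\Ric(K,K)=0$ on $\cH$. By \eqref{EM}, the one-form $\cF(K,\cdot)$ is null there. It also annihilates $K$, so it is proportional to $K^\flat$. That is,
\begin{equation}\label{FK}
\cF(K,X)=0\quad\text{for all }X\in T\cH.
\end{equation}

\begin{lemma}\label{sign}
If $\Lambda\leq0$, then $A\leq0$. Equality implies $\Lambda=0$, $h=0$ and $\Ric(\gamma)=0$.
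\end{lemma}

\begin{proof}
We repeat the argument of \cite{DL,Co}. The horizon equations \cite{KuL} are
\[
F=\tfrac12|h|^2-\tfrac12\operatorname{div}h+\Ric(K,\pa_r),\qquad
\Ric(\gamma)=\tfrac12h\otimes h-\tfrac12\Lie_{h^\sharp}\gamma+\Ric|_{TS}.
\]
Put $E=\cF(K,\pa_r)$ and $B=\cF|_{TS}$. By \eqref{EM}, \eqref{ZA} and \eqref{FK}, the first equation becomes
\[
A=\tfrac12\Delta\Gamma-\tfrac12Z(\log\Gamma)-\frac{|Z|^2}{2\Gamma}+\Gamma\left(\Lambda-\tfrac{2(n-1)}nE^2-\tfrac1nB_{ij}B^{ij}\right).
\]
The first two terms integrate to zero, so $A\leq0$. If $A=0$, then $\Lambda,Z,E,B$ vanish, and then $\Gamma$ is constant. Hence $h=0$, and the second equation gives $\Ric(\gamma)=0$.
\end{proof}

\begin{example}[compare \cite{MI}]\label{wave}
For $(x,y)$ in a torus, consider
\[
g=2\,dv\,dr+a(r)^2\left(e^{2f(r)}dx^2+e^{-2f(r)}dy^2\right),\qquad a''+f'^2a=0,\quad a(0)=1.
\]
This metric is Ricci-flat, and $\{r=0\}$ is a degenerate horizon with $Z=0$ and $A=0$. It is flat exactly where $(a^2f')'=0$. Take $f=0$ for $r\leq0$ and $f=e^{-1/r}$ for $r>0$. Then $g$ is smooth and is flat on one side only, so it is not analytic in any atlas.
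\end{example}

\subsection{Analyticity along geodesics}
The next criterion adapts the classical results on smooth functions which are analytic on lines; see \cite{BoS}. We denote the curvature tensor by $R$.

\begin{lemma}\label{lines}
Let $x_0\in\cH$, let $L_0\in T_{x_0}M$ be transverse to $\cH$, and fix a smooth frame near $x_0$. For $L\in TM|_{\cH}$ close to $L_0$, transport this frame in parallel along the geodesic $\rho\mapsto\exp(\rho L)$, $|\rho|<\delta$. Assume that the resulting components of $R$ and $\cF$ extend holomorphically to the disc $|\rho|<\delta$ and are bounded there by $C$, with $\delta$ and $C$ independent of $L$. Then $g$ and $\cF$ are analytic in some smooth chart around $x_0$.
\end{lemma}

\begin{proof}
Let $o=\exp(-\eta L_0)$, where $0<\eta<\delta/10$ is so small that $x_0=\exp_o\xi_0$ lies in a normal neighborhood of $o$. Let $O\subset T_oM$ be a small cube centered at $\xi_0$. For $\xi\in O$, the geodesic $s\mapsto\exp_o(s\xi)$ meets $\cH$ at a value of $s$ close to $1$, with velocity close to $\eta L_0$. So the components of $R$ and $\cF$ in the frame transported from $o$ are holomorphic and uniformly bounded for $|s|<4$.

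The vector $(d\exp_o)_{s\xi}\,\xi'$ equals $J(s)/s$, where $J$ is the Jacobi field with $J(0)=0$ and $J'(0)=\xi'$. In the parallel frame the Jacobi equation is linear, with bounded holomorphic coefficients. Hence, for each component $f$ of $\exp_o^*g$ or $\exp_o^*\cF$, the functions $s\mapsto f(s\xi)$, $\xi\in O$, are holomorphic and uniformly bounded for $|s|\leq3$.

Write $f(s\xi)=\sum_kf_k(\xi)s^k$. As $f$ is smooth at $0$, each $f_k$ is a homogeneous polynomial of degree $k$. The Cauchy estimates give $|f_k|\leq C3^{-k}$ on $O$. By Bernstein's inequality, a polynomial of degree at most $k$ which is bounded by $1$ on $[-1,1]$ is bounded by $\beta^k$ inside the ellipse with foci $\pm1$ and sum of semiaxes $\beta$. We apply it in each variable, with $\beta^{n+2}=3/2$. This gives $|f_k|\leq C2^{-k}$ on a fixed complex neighborhood of $\xi_0$. Since $f=\sum f_k$ on $O$, the function $f$ is analytic near $\xi_0$.
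\end{proof}

A smooth isometry between analytic metrics commutes with the exponential maps, so it is analytic. Thus charts as in Lemma~\ref{lines} are always analytically compatible.

\subsection{Two facts from complex analysis}
Both statements below are classical, and we include the short proofs. Let $\mathcal R$ be the rectangle $\frac12<\re\mu<3$, $|\im\mu|<3$.

\begin{lemma}\label{cartan}
Let $f$ be holomorphic in $\mathcal R$, with $|f|\leq e^{b}$ and $|f(1+2i)|\geq e^{-b}$, where $b\geq1$. Then there is $\sigma\in[1,2]$ such that $|f|\geq e^{-Cb}$ on $\sigma+i[-2,2]$. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix an open rectangle $\mathcal R'\Subset\mathcal R$ containing $\mathcal R''=[1,2]+i[-2,2]$. By Jensen's inequality, $f$ has at most $Cb$ zeros $\mu_j$ in $\mathcal R'$. Put $f_1=f/\prod(\mu-\mu_j)$. Then $|f_1|\leq e^{Cb}$ by the maximum principle, and $|f_1(1+2i)|\geq e^{-Cb}$. Harnack's inequality in $\mathcal R'$ gives $|f_1|\geq e^{-Cb}$ on $\mathcal R''$. Finally, the mean of $\sum_j\log|\sigma-\re\mu_j|$ over $\sigma\in[1,2]$ is at least $-Cb$.
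\end{proof}

\begin{lemma}\label{PL}
Let $f$ be a bounded holomorphic function in the sector $|\arg t|<\theta$, with values in a Banach space. If $\|f(t)\|\leq C\exp(-ct^\beta)$ for $t>0$, where $c>0$ and $\beta>\pi/(2\theta)$, then $f=0$.
\end{lemma}

\begin{proof}
In the variable $\tau=t^{\pi/(2\theta)}$, the function $f$ is bounded in the right half-plane and decays faster than any exponential on the positive axis. Apply the Phragm\'en--Lindel\"of principle to $e^{b\tau}f$, first in the two quadrants and then in the half-plane. We get $\|f\|\leq e^{-b\re\tau}\sup\|f\|$ for every $b>0$.
\end{proof}

\section{The Fuchsian system associated with a horizon}

\subsection{Fuchsian systems}
Let $E',E''$ be real vector bundles over a closed $n$-manifold $S$. Let $U=(u,w)$ be a section of $E'\oplus E''$ which depends on a variable $\rho$. We put $\pa_0=\rho\pa_\rho$, let Greek indices run over $0,1,\dots,n$, and write $\pa U=(\pa_\mu U)$. By a {\em Fuchsian system} we mean a system which, in local coordinates and trivializations, has the form
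\begin{equation}\label{FS}
\alpha^{\mu\nu}(x,U)\,\pa_\mu\pa_\nu u=Q(x,U,\pa U),\qquad\pa_0w=G(x,U).
\end{equation}
Here the $\alpha^{\mu\nu}=\alpha^{\nu\mu}$ are scalar, and $\alpha^{\mu\nu},Q,G$ are real polynomials in the indicated unknowns, with coefficients smooth in $x$.

\begin{theorem}\label{fuchs}
Let $U$ be a real solution of \eqref{FS} which is $C^\infty$ on $[-\rho_0,\rho_0]\times S$, and let $U_0=U|_{\rho=0}$. Assume that
\begin{equation}\label{symbol}
\alpha^{\mu\nu}(x,U_0)\,\pa_\mu\pa_\nu=\pa_0^2+2W^i\pa_i\pa_0+\varepsilon q^{ij}\pa_i\pa_j,
\end{equation}
where $q$ is a Riemannian metric and $W$ is a vector field on $S$. Assume further that either $\varepsilon=-1$, or $\varepsilon=1$ and $|W|_q<\sin\frac\pi{2n+2}$.

Then there are $\delta,C>0$ such that, for each $x\in S$, the restriction of $U(\cdot,x)$ to $(-\delta,\delta)$ extends holomorphically to the disc $|\rho|<\delta$, with $|U|\leq C$. The same $\delta$ and $C$ serve for any family of solutions which have the same $U_0$ and are bounded in $C^\infty$.
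\end{theorem}

No analyticity in $x$ is assumed or asserted here. We prove Theorem~\ref{fuchs} in Sections 4 and 5. In the rest of this section we show that it applies to \eqref{EM}. We couple a wave equation for the curvature to transport equations for a frame, a device familiar from unique continuation problems; see, e.g., \cite{AIK}.

\subsection{Geodesic coordinates and rescaled frames}\label{frames}
Let $\cH$ be admissible. Fix $Y$ as in Definition~\ref{adm}, with $Y=0$ if $A>0$. Let $L$ be any smooth section of $TM|_S$ with $g(L,K)=\Gamma$. It need not be null. If $\varphi_v$ is the flow of $K$, the map $(v,\rho,x)\mapsto\varphi_v(\exp_x\rho L)$ defines new coordinates near $S$, in which $K=\pa_v$. For $\rho\neq0$ consider the frame
\begin{equation}\label{bframe}
V=\rho^{-1}\pa_v,\qquad D=\rho\pa_\rho,\qquad\pa_1,\dots,\pa_n,
\end{equation}
dual to $\rho\,dv$, $d\rho/\rho$, $dx^i$. We call a tensor {\em regular} if its components in this frame are independent of $v$ and extend smoothly across $\rho=0$. Their restriction to $\rho=0$ is its {\em boundary value}.

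Denote the Gaussian null coordinates for a moment by $(\hat v,r,\hat x)$. We have $\hat v=v+O(\rho)$, $r=\Gamma\rho+O(\rho^2)$ and $\hat x=x+O(\rho)$, with smooth remainders independent of $v$. So the one-forms $r\,d\hat v$, $dr/r$, $d\hat x^i$ are regular, with boundary values
\[
\Gamma\rho\,dv,\qquad d\rho/\rho+d\Gamma/\Gamma,\qquad dx^i.
\]
By \eqref{GNC} and \eqref{ZA}, the metric is regular, with boundary value
\[
\Gamma\left(A(\rho\,dv)^2+2(\rho\,dv)\frac{d\rho}\rho\right)+\gamma_{ij}(dx^i+Z^i\rho\,dv)(dx^j+Z^j\rho\,dv).
\]
This is nondegenerate. Hence $g^{-1}$ is regular, with boundary value
\begin{equation}\label{inverse}
\Gamma^{-1}\bigl(2(V-Z)D-AD^2\bigr)+\gamma^{ij}\pa_i\pa_j,
\end{equation}
where the products are symmetric tensor products. By \eqref{FK}, $\cF$ has smooth coefficients with respect to $r\,d\hat v$, $dr/r$, $d\hat x^i$. So $\cF$ is regular, and its boundary value does not depend on $L$.

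The field $Y$ is tangent to $\cH$ and commutes with $K$. It is therefore regular, with a boundary value of the form $\bar Y+cD$. The equation $(\Lie_Yg)(V,D)=0$ gives $\bar Y\Gamma+c\Gamma=0$ at $\rho=0$. So $c=0$ by \eqref{Yinv}.

The only nonzero bracket in \eqref{bframe} is $[D,V]=-V$. By the Koszul formula, $\nabla T$ is regular whenever $T$ is, and its boundary value is determined by those of $g$ and $T$. In the same way $R$ is regular, with a boundary value determined by that of $g$.

Let $E_i$ and $E_-$ be the parallel fields along the $\rho$-lines which equal $\pa_i$ and $K$ on $\cH$. Put
\[
e_+=D,\qquad e_i=E_i,\qquad e_-=\rho^{-1}E_-.
\]
Then $\nabla_De_a=\kappa_ae_a$, where $\kappa_\pm=\pm1$ and $\kappa_i=0$.

\begin{lemma}\label{frame}
The fields $e_a$ are regular. Their boundary values are linearly independent and do not depend on $L$.
\end{lemma}

\begin{proof}
The coordinate components of $E_i-\pa_i$ and of $E_--\pa_v$ are $O(\rho)$. So $e_i$ is regular, with boundary value $\pa_i$ modulo $D$. Next, $g_{vv}=O(\rho^2)$, $g_{vi}=O(\rho)$ and $g_{v\rho}=\Gamma+O(\rho)$. Therefore
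\[
0=g(E_-,E_-)=2\Gamma\,d\rho(E_-)+O(\rho^2).
\]
Thus $d\rho(E_-)=O(\rho^2)$, and $e_-$ is regular, with boundary value $V$ modulo $D$ and the $\pa_i$. This proves the independence.

The operator $\nabla_D$ acts on boundary values as a pointwise endomorphism, which does not depend on $L$. The boundary values of $e_+,e_i,e_-$ are the projections of $D,\pa_i,V$ to its eigenspaces with eigenvalues $1,0,-1$, respectively.
\end{proof}

\subsection{The reduced equations}
On functions independent of $v$, the field $e_a$ acts as $e_a^\mu\pa_\mu$, with $\pa_0=D$. Define $\omega$ by $\nabla_{e_a}e_b=\omega_{ab}^ce_c$. Our unknowns are the following, with all components taken in the frame $(e_a)$:
\[
u=(R,\ \cF,\ \nabla\cF),\qquad w=(e_a^\mu,\ \omega_{ab}^c,\ g,\ g^{-1},\ Y,\ \nabla Y).
\]
A change of coordinates on $S$ transforms $e_i$ and $\pa_i$ by the same matrix, which is independent of $\rho$. So all the unknowns are sections of fixed vector bundles over $S$, once we subtract from $\omega_{aj}^k$ the Christoffel symbols of $\gamma$ contracted with $e_a^i$.

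\begin{proposition}\label{reduction}
The section $U=(u,w)$ is smooth across $\rho=0$ and solves a Fuchsian system which satisfies the hypotheses of Theorem~\ref{fuchs}. Neither the system nor $U_0$ depends on $L$.
\end{proposition}

\begin{proof}
The assertions about smoothness and about $U_0$ were shown in Section~\ref{frames}. Since $\nabla$ is torsion-free, $[D,e_a]=\kappa_ae_a-\omega_{a+}^ce_c$. Together with the definition of the curvature, this gives
\begin{align*}
\pa_0e_a^\mu&=\kappa_ae_a^\mu-\omega_{a+}^ce_c^\mu,\\
\pa_0\omega_{ab}^c&=(\kappa_a+\kappa_b-\kappa_c)\,\omega_{ab}^c-\omega_{a+}^d\omega_{db}^c+\bigl(R(e_+,e_a)e_b\bigr)^c.
\end{align*}
For any regular tensor $T$, each component of $\nabla_DT$ is obtained from the same component of $T$ by applying $\pa_0$ plus an integer. We use this in the identities
\[
\nabla_Dg=0,\qquad\nabla_Dg^{-1}=0,\qquad\nabla_DY=(\nabla Y)(e_+),\qquad\nabla_D\nabla Y=R(e_+,Y),
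\]
the last of which holds for every Killing field. Altogether we obtain $\pa_0w=G(x,U)$.

Let $*$ denote linear combinations of contractions of tensor products. The Maxwell equations and the second Bianchi identity imply
\[
\Box\cF=R*\cF,\qquad\Box\nabla\cF=\nabla R*\cF+R*\nabla\cF,\qquad\Box R=R*R+g*\nabla^2\Ric.
\]
By \eqref{EM}, $\nabla^2\Ric=\cF*\nabla^2\cF+\nabla\cF*\nabla\cF$. Moreover, $Y$ preserves $g$ and $\cF$. So the triple $T=(R,\cF,\nabla\cF)$ satisfies
\[
\Box T=T*T+T*\nabla T,\qquad\nabla_YT+\nabla Y*T=0.
\]
We write both equations in the frame $(e_a)$ and apply $\pa_0$ to the second one. This expresses
\[
g^{ab}e_a^\mu e_b^\nu\,\pa_\mu\pa_\nu u\qquad\text{and}\qquad Y^ae_a^\nu\,\pa_0\pa_\nu u
\]
as polynomials in $U$ and $\pa U$. Add $2/\Gamma$ times the second relation to the first, and multiply the sum by $-\Gamma/A$. The result has the form of the first equation in \eqref{FS}. By \eqref{inverse}, it satisfies \eqref{symbol} with
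\[
\varepsilon=-\operatorname{sign}A,\qquad q=\frac{|A|}\Gamma\gamma,\qquad W=\frac{Z-\bar Y}A,\qquad|W|_q=\frac{|Z-\bar Y|_\gamma}{\sqrt{|A|\Gamma}}.
\]
So the hypothesis of Theorem~\ref{fuchs} is exactly admissibility. We have worked in a chart on $S$. Summing the local systems with a partition of unity gives a global system with the same properties.
\end{proof}

\section{Fuchsian systems and regularity in the hyperbolic case}

\subsection{The indicial family}\label{indicial}
In this subsection $\varepsilon=\pm1$. We equip $E'$ and $E''$ with metrics and compatible connections, and complexify them. In Sections 4 and 5, $\nabla$ denotes these connections and $\Delta\leq0$ is the connection Laplacian of $q$.

Letting $\rho\to0$ in \eqref{FS}, we see that $U_0$ is itself a solution. We put $U=U_0+y$, $y=(y',y'')$, and write \eqref{FS} as
\[
\cE(y):=\cL y+\cN(y)=0.
\]
Here $\cL=\cL(\pa_0)$ is linear, and $\cN$ contains the terms of degree at least two. The coefficients do not depend on $\rho$. The {\em indicial family} has the form
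\[
\cL(\lambda)y=\bigl(\cP(\lambda)y'+(\lambda B_0+B_1)y,\ \lambda y''+B_2y\bigr),\qquad\cP(\lambda)=\lambda^2+2\lambda\nabla_W+\varepsilon\Delta,
\]
where $B_0,B_2$ are bundle maps and $B_1$ is a first order operator on $S$.

Fix an integer $s>(n+1)/2$. If $I$ is a compact interval or a circle, with coordinate $\tau$, we define the Hilbert spaces
\begin{align*}
\cX(I)&=\{y:\ y'\in H^{s+2}(I\times S),\ \ y'',\pa_\tau y''\in H^{s+1}(I\times S)\},\\
\cY(I)&=H^s(I\times S)\times H^{s+1}(I\times S).
\end{align*}
Elements of $\cX(I)$ are continuous in $\tau$ with values in $H^s(S)\subset C^0(S)$. Below, $\pa_0$ always acts as a smooth multiple of $\pa_\tau$. Since $H^s$ and $H^{s+1}$ are algebras, $\cE\colon\cX(I)\to\cY(I)$ is a continuous polynomial map. On the unit ball we have
\begin{equation}\label{quad}
\|\cN(y)-\cN(\tilde y)\|_{\cY(I)}\leq C\bigl(\|y\|_{\cX(I)}+\|\tilde y\|_{\cX(I)}\bigr)\|y-\tilde y\|_{\cX(I)}.
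\end{equation}

For sections over $S$ and $|\lambda|\geq1$, put $\|f\|_{m,\lambda}=\|(|\lambda|^2-\Delta)^{m/2}f\|_{L^2(S)}$ and
\[
\|y\|^2_{\cX_\lambda}=\|y'\|^2_{s+2,\lambda}+|\lambda|^2\|y''\|^2_{s+1,\lambda},\qquad
\|f\|^2_{\cY_\lambda}=\|f'\|^2_{s,\lambda}+\|f''\|^2_{s+1,\lambda}.
\]
The terms with $B_0,B_1,B_2$ are bounded in $\cY_\lambda$ by $C\|y\|_{s+1,\lambda}$. Hence, as operators $\cX_\lambda\to\cY_\lambda$,
\begin{equation}\label{diag}
\cL(\lambda)=\operatorname{diag}(\cP(\lambda),\lambda)+O(|\lambda|^{-1}).
\end{equation}

We use the standard theorem on ellipticity with a parameter \cite{AV}. Suppose that the symbol $\lambda^2+2i\lambda\,\xi(W)-\varepsilon|\xi|^2$ is nonzero for $(\lambda,\xi)\neq0$, with $\lambda$ in a closed cone. Then, for large $\lambda$ in that cone, $\cP(\lambda)$ is invertible and $\|\cP(\lambda)^{-1}f\|_{s+2,\lambda}\leq C\|f\|_{s,\lambda}$.

If $\varepsilon=-1$ and $\lambda$ is real, the symbol has real part $\lambda^2+|\xi|^2$. If $\varepsilon=1$, its roots are $\lambda=-i\xi(W)\pm(|\xi|^2-\xi(W)^2)^{1/2}$. They satisfy $|\lambda|=|\xi|$ and $|\im\lambda|\leq|W||\lambda|$, where $|W|<1/\sqrt2$. With \eqref{diag} this proves the following.

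\begin{lemma}\label{param}
For large $|\lambda|$, the operator $\cL(\lambda)\colon\cX_\lambda\to\cY_\lambda$ has a uniformly bounded inverse on the positive axis if $\varepsilon=-1$, and in the cone $|\im\lambda|\geq|\re\lambda|$ if $\varepsilon=1$.
\end{lemma}

We denote by $\sum_{j\geq1}y_j\rho^j$ the Taylor series of $y$, and by $p=\sum_{j=1}^Ny_j\rho^j$ its Taylor polynomial of degree $N$. Then $\cE(p)$ is a polynomial in $\rho$ divisible by $\rho^{N+1}$.

\subsection{Proof of Theorem~\ref{fuchs} for $\varepsilon=-1$}
We first show that the Taylor series converges. Choose $N\geq1$ so that Lemma~\ref{param} applies to all integers $j>N$. We work on the circle $\rho=\delta e^{i\tau}$, where $\pa_0=-i\pa_\tau$. Let $\cX^+$ and $\cY^+$ be the subspaces of $\cX$ and $\cY$ in which only the frequencies $j>N$ occur. By Parseval's identity, $\cL\colon\cX^+\to\cY^+$ is an isomorphism. It does not depend on $\delta$.

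We have $\|p\|_\cX=O(\delta)$ and $\|\cE(p)\|_\cY=O(\delta^{N+1})$. By \eqref{quad}, for small $\delta$ the map
\[
z\longmapsto-\cL^{-1}\bigl(\cE(p)+\cN(p+z)-\cN(p)\bigr)
\]
is a contraction of the ball of radius $\delta$ in $\cX^+$. Its fixed point gives a solution $\tilde y=p+z$. This solution is holomorphic in $|\rho|<\delta$ with values in $H^{s+2}(S)\times H^{s+1}(S)$, and it is bounded in $C^0(S)$. The equation expresses $\cL(j)y_j$ through $y_1,\dots,y_{j-1}$, and $\cL(j)$ is injective for $j>N$. So $\tilde y$ and $y$ have the same Taylor series.

It remains to show that the flat difference $z=y-\tilde y$ vanishes. We use an energy estimate, as is done for vacuum metrics in \cite{Zh}. Decrease $\delta$ so that, for real $|\rho|\leq\delta$, we have $\alpha^{00}(x,U)>0$ and $(\alpha^{ij}(x,U))$ is negative definite. Subtracting the two systems gives
\[
|\alpha^{\mu\nu}(x,U)\nabla_\mu\nabla_\nu z'|+|\pa_0z''|+|\pa_0\nabla z''|\leq C\bigl(|z|+|\nabla z|+|\pa_0z'|\bigr),
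\]
where $\nabla_0=\pa_0$. Put
\[
e(\rho)=\int_S\alpha^{00}|\pa_0z'|^2-\alpha^{ij}\langle\nabla_iz',\nabla_jz'\rangle+|z|^2+|\nabla z''|^2.
\]
Differentiating and integrating by parts, we get
\[
\pa_0e=-2\int_S\alpha^{0i}\nabla_i|\pa_0z'|^2+O(e)=O(e).
\]
So $e(\rho)\geq(\rho/\rho_1)^Ce(\rho_1)$ whenever $0<\rho/\rho_1\leq1$ and $|\rho_1|\leq\delta$. As $e$ vanishes to infinite order at $0$, we conclude that $z=0$.

The choice of $\delta$ and the bound for $\tilde y$ involved only the system, $U_0$, $\rho_0$ and finitely many derivatives of $U$. This gives the uniformity. \qed

\section{Regularity of smooth solutions in the elliptic case}

In this section we prove Theorem~\ref{fuchs} for $\varepsilon=1$. We consider $\rho>0$ and put $\rho=e^{-t}$, so that $\pa_0=-\pa_t$. The system is invariant under translations in $t$. By the assumption on $W$, we can fix angles
\begin{equation}\label{theta}
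\frac\pi2\cdot\frac n{n+1}<\theta<\theta'<\frac\pi2\qquad\text{with}\qquad\max_S|W|<\cos\theta'.
\end{equation}

\subsection{Continuation to a sector}
We use a version of the parameter trick (see \cite{An}), in which a short interval is deformed into a steep complex path. Choose $H>\tan\theta$ and a real function $\phi\in C_c^\infty(-1,1)$, equal to $1$ on an interval $[-c_0,c_0]$, such that $H\max|\phi'|<\tan\theta'$. This is possible because $\max|\phi'|$ can be made arbitrarily close to $1$. Let $\Omega$ be a thin open rectangle, symmetric about both axes and containing $i[-H,H]$, such that
\[
\re(1+\zeta\phi')\geq\tfrac12,\qquad|\arg(1+\zeta\phi')|\leq\theta'\qquad\text{for }\zeta\in\overline\Omega.
\]
For $0<\ell\leq1$ put $I=[-\ell,\ell]$, $J=[-c_0\ell,c_0\ell]$ and
\[
\psi_\zeta(\tau)=\tau+\ell\zeta\phi(\tau/\ell),\qquad m(\tau)=\psi_\zeta'(\tau)=1+\zeta\phi'(\tau/\ell).
\]
Let $\cE_\zeta=\cL_\zeta+\cN_\zeta$ be obtained from $\cE$ by replacing $\pa_t$ with $m^{-1}\pa_\tau$. Let $\cX^0\subset\cX(I)$ be the subspace defined by $y'(\pm\ell)=0$ and $y''(\ell)=0$.

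\begin{lemma}\label{iso}
If $\ell$ is small, then $\cL_\zeta\colon\cX^0\to\cY(I)$ is an isomorphism for all $\zeta\in\overline\Omega$.
\end{lemma}

\begin{proof}
Let $\cP_\zeta=(m^{-1}\pa_\tau)^2-2m^{-1}\pa_\tau\nabla_W+\Delta$. If $y'(\pm\ell)=0$, then
\[
-\re\int\langle m\cP_\zeta y',y'\rangle=\int\re(m^{-1})|\pa_\tau y'|^2+(\re m)|\nabla y'|^2-2\re\langle\nabla_Wy',\pa_\tau y'\rangle,
\]
with integrals over $I\times S$. We have $\re(m^{-1})\re m=\cos^2(\arg m)\geq\cos^2\theta'$. By \eqref{theta} and the Poincar\'e inequality $\|y'\|_{L^2}\leq C\ell\|\pa_\tau y'\|_{L^2}$, it follows that
\begin{equation}\label{coercive}
-\re\int\langle m\cP_\zeta y',y'\rangle\geq c\|y'\|^2_{H^1},
\end{equation}
with $c>0$ independent of $\ell$ and $\zeta$. By the Lax--Milgram lemma and boundary regularity, $\cP_\zeta\colon H^{s+2}\cap H^1_0\to H^s$ is an isomorphism.

The terms in which $B_0,B_1,B_2$ act on $y'$ are compact operators $\cX^0\to\cY(I)$. Without them, $\cL_\zeta$ is triangular. One diagonal entry is $\cP_\zeta$. The other is an ordinary differential operator in $\tau$, which is invertible under the condition $y''(\ell)=0$. So $\cL_\zeta$ is Fredholm of index zero.

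Suppose that $y\in\cX^0$ and $\cL_\zeta y=0$. The second equation and its derivative along $S$ give $\|y''\|_{H^1}\leq C\|y'\|_{H^1}$, by Gr\"onwall's inequality. The first equation and \eqref{coercive} then give
\[
c\|y'\|_{H^1}^2\leq C\|y'\|_{H^1}\|y'\|_{L^2}\leq C\ell\|y'\|^2_{H^1}.
\]
The constants do not depend on $\ell$ or $\zeta$, so $y=0$ for small $\ell$.
\end{proof}

We fix such an $\ell$. By compactness of $\overline\Omega$, the inverses $\cL_\zeta^{-1}$ are uniformly bounded, and \eqref{quad} holds uniformly for $\cN_\zeta$. The holomorphic continuations below take values in $H^s(S)$.

\begin{lemma}\label{step}
There are $\eta,C_0>0$ with the following property. Let $y\in\cX(I)$ be a complex solution of $\cE(y)=0$ with $\|y\|_{\cX(I)}\leq\eta$. Then $y$ continues holomorphically to $J+\ell\Omega$, and $y(\cdot+\ell\zeta)$ is a solution in $\cX(J)$ for each $\zeta\in\Omega$. If $p$ is a polynomial in $e^{-t}$ with smooth coefficients and $\|p\circ\psi_\zeta\|_{\cX(I)}\leq\eta$, then
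\begin{equation}\label{stab}
\|(y-p)(\cdot+\ell\zeta)\|_{\cX(J)}\leq C_0\bigl(\|y-p\|_{\cX(I)}+\|\cE(p)\circ\psi_\zeta\|_{\cY(I)}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
If $\eta$ is small, the map $z\mapsto-\cL_\zeta^{-1}(\cL_\zeta y+\cN_\zeta(y+z))$ is a contraction of a fixed small ball in $\cX^0$. So there is a unique $z$ in this ball for which $y_\zeta=y+z$ solves $\cE_\zeta(y_\zeta)=0$. We have $\|y_\zeta\|_{\cX(I)}\leq C\eta$. The iterates are holomorphic in $\zeta$ and converge uniformly, so $y_\zeta$ is holomorphic in $\zeta\in\Omega$.

For real $\zeta$, the map $\psi_\zeta$ is a diffeomorphism of $I$ which is the identity near the endpoints. So $y\circ\psi_\zeta$ lies in $y+\cX^0$, has norm at most $C\eta$, and solves $\cE_\zeta=0$. For small $\eta$, uniqueness gives $y_\zeta=y\circ\psi_\zeta$. In particular, $y_\zeta(\tau)=y(\tau+\ell\zeta)$ for $\tau\in J$ and real $\zeta$. For each $\tau\in J$, this formula continues $y$ to the rectangle $\tau+\ell\Omega$. The continuations agree on overlaps by the identity theorem. Since $m=1$ on $J$, the translates are solutions.

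Now put $z=y_\zeta-p\circ\psi_\zeta$. Then $z-(y-p)\in\cX^0$ and
\[
\cL_\zeta z=-\cE(p)\circ\psi_\zeta-\bigl(\cN_\zeta(y_\zeta)-\cN_\zeta(p\circ\psi_\zeta)\bigr).
\]
Hence $\|z\|\leq C\bigl(\|y-p\|+\|\cE(p)\circ\psi_\zeta\|+\eta\|z\|\bigr)$. For small $\eta$ this gives \eqref{stab}.
\end{proof}

We return to our solution $y$ and its Taylor polynomial $p$ of degree $N$, both viewed as functions of $t$. For complex $t$ we write $|y|_t=\|y(t+\cdot)\|_{\cX(I)}$. Each application of Lemma~\ref{step} loses a constant factor. This factor does not depend on $N$, so the decay of $y-p$ compensates for it when $N$ is large.

\begin{proposition}\label{sector}
The solution $y$ continues to a bounded holomorphic function in a sector $|\arg(t-t_0)|<\theta$. The translate $y(\cdot+2\pi i)$ is a solution, and for every sufficiently large $N$ we have
\begin{equation}\label{asym}
|y-p|_t+|y-p|_{t+2\pi i}=O(e^{-Nt})\qquad\text{as }t\to+\infty.
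\end{equation}
\end{proposition}

\begin{proof}
By Taylor's formula, and since $\rho^{N+1}$ divides $\cE(p)$, there is a constant $C_N$ such that $|y-p|_t\leq C_Ne^{-Nt}$ for large real $t$, and
\[
\|p(t+\psi_\zeta)\|_{\cX(I)}\leq C_Ne^{-\re t},\qquad\|\cE(p)(t+\psi_\zeta)\|_{\cY(I)}\leq C_Ne^{-N\re t}
\]
for $\re t\geq0$ and $\zeta\in\Omega$. Cover $I$ by the interiors of $n_0$ translates of $J$ with centers in $I$. Put $\ell'=H\ell/\tan\theta$, so that $\ell'>\ell$. Let $N$ be so large that
\begin{equation}\label{N}
2n_0C_0\leq e^{N(\ell'-\ell)},
\end{equation}
and then take $a$ large, with $2C_Ne^{-a}\leq\eta$. Consider the half-strips
\[
\Sigma_j=\{t:\ \re t\geq a+j\ell',\ |\im t|\leq jH\ell\},\qquad j=0,1,2,\dots
\]
We claim that $y$ continues along vertical segments to $\Sigma_j+I$, and that for $t\in\Sigma_j$ the function $y(t+\cdot)$ is a solution with
\begin{equation}\label{ind}
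|y-p|_t\leq C_Ne^{-N(\re t-j\ell')}.
\end{equation}

This holds for $j=0$. Assume it for some $j$. Then $|y|_t\leq\eta$ on $\Sigma_j$, so Lemma~\ref{step} applies at every point of $\Sigma_j$. Write a point of $\Sigma_{j+1}$ as $t=t'+\ell\zeta$, with $\zeta\in i[-H,H]$ and $|\im t'|\leq jH\ell$. Then $t'+I\subset\Sigma_j$. We apply Lemma~\ref{step} at the $n_0$ chosen centers in $t'+I$. This continues $y$ to a neighborhood of $t+I$, and \eqref{stab} gives
\[
|y-p|_t\leq2n_0C_0C_Ne^{-N(\re t-\ell-j\ell')}.
\]
By \eqref{N}, this implies \eqref{ind} for $j+1$.

The union of the $\Sigma_j$ contains the sector $|\arg(t-a-\ell')|<\theta$, and $|y|_t\leq\eta$ there. The continuations obtained for different $N$ agree by the identity theorem. Finally, \eqref{asym} is \eqref{ind} for a fixed $j$ with $jH\ell\geq2\pi$.
\end{proof}

\subsection{A Carleman estimate}
The family $\cL(\lambda)$ need not be self-adjoint, and we know nothing about gaps between the points where it is not invertible. The following weak bound will be enough.

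\begin{lemma}\label{resolvent}
For each large real $k$ there is $\sigma\in[k,2k]$ such that $\cL(\lambda)$ is invertible on the line $\re\lambda=\sigma$, with $\|\cL(\lambda)^{-1}\|_{\cY_\lambda\to\cX_\lambda}\leq e^{Ck^n}$. The constant $C$ is independent of $k$.
\end{lemma}

\begin{proof}
The part $|\im\lambda|\geq2k$ of the line is covered by Lemma~\ref{param}. So let $\lambda\in k\mathcal R$. There the norms of $\cX_\lambda,\cY_\lambda$ are uniformly equivalent to those of $\cX_k,\cY_k$, and we use the latter.

Put $\mathcal By=((\lambda^2+k^2+2\lambda\nabla_W)y',0)$. By \eqref{diag}, $\cL-\mathcal B=\operatorname{diag}(\Delta-k^2,\lambda)+O(k^{-1})$ has a uniformly bounded inverse. Let $\Pi$ be the orthogonal projection of $\cX_k$ onto the span of the pairs $(y',0)$, where $y'$ is an eigensection of $-\Delta$ with eigenvalue at most $(bk)^2$. Since $\|\mathcal By\|_{\cY_k}\leq Ck\|y'\|_{s+1,k}$, we have $\|\mathcal B(1-\Pi)\|\leq C/b$. We fix $b$ so large that $\tilde\cL=\cL-\mathcal B\Pi$ also has a uniformly bounded inverse. By Weyl's law, $\Pi$ has rank at most $Ck^n$.

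Now $\cL=\tilde\cL(1+\tilde\cL^{-1}\mathcal B\Pi)$. The second factor is uniformly bounded and block triangular. Its diagonal blocks are the identity on $\ker\Pi$ and a matrix $\mathcal M(\lambda)$ on the range of $\Pi$, which is holomorphic in $\lambda$. Therefore
\[
\|\cL^{-1}\|\leq C(1+\|\mathcal M^{-1}\|),\qquad\|\mathcal M^{-1}\|\leq C\|\cL^{-1}\|.
\]
The singular values of $\mathcal M$ are uniformly bounded, and there are at most $Ck^n$ of them. So $f=\det\mathcal M$ satisfies
\[
|f|\leq e^{Ck^n},\qquad\|\mathcal M^{-1}\|\leq e^{Ck^n}/|f|.
\]
At $\lambda=k(1+2i)$, Lemma~\ref{param} bounds $\mathcal M^{-1}$ uniformly, so $|f|\geq e^{-Ck^n}$ at this point. It remains to apply Lemma~\ref{cartan} to $f(k\mu)$.
\end{proof}

Let $z$ vanish for $t\leq0$, and suppose that $|z|_t$ is finite and decays faster than any exponential as $t\to+\infty$. The transform $z\mapsto\int e^{\lambda t}z\,dt$ turns $\cL$ into $\cL(\lambda)$. By Plancherel's theorem on the line $\re\lambda=\sigma$ and Fubini's theorem, Lemma~\ref{resolvent} gives
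\begin{equation}\label{carleman}
\int e^{2\sigma t}|z|_t^2\,dt\leq e^{C_1k^n}\int e^{2\sigma t}\|\cL z\|^2_{\cY(t+I)}\,dt,
\end{equation}
with $C_1>0$ independent of $k$ and $z$.

\subsection{Proof of Theorem~\ref{fuchs} for $\varepsilon=1$}
Put
\[
z(t)=y(t+2\pi i)-y(t).
\]
By Proposition~\ref{sector}, $z$ is bounded and holomorphic in a sector of half-angle $\theta$ with real vertex. Since $p$ has period $2\pi i$, \eqref{asym} shows that $|z|_t$ decays faster than any exponential on the real axis. It also shows that $|y|_t+|y|_{t+2\pi i}=O(e^{-t})$. Subtracting the two equations and using \eqref{quad}, we get, for large real $t$,
\begin{equation}\label{ineq}
\|\cL z\|_{\cY(t+I)}\leq Ce^{-t}|z|_t.
\end{equation}

Let $k$ be large, let $\sigma$ be as in Lemma~\ref{resolvent}, and put $T=C_1k^n$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. We apply \eqref{carleman} to $\chi(t-T)z$ and use \eqref{ineq} for $t\geq T+2$. The finite integral $\mathcal I=\int_{T+2}^\infty e^{2\sigma t}|z|_t^2\,dt$ then satisfies
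\[
\mathcal I\leq Ce^T\bigl(e^{-2T}\mathcal I+e^{2\sigma(T+2)}\bigr),
\]
with $C$ independent of $k$. For large $k$ we can absorb the first term, so $\mathcal I\leq Ce^{T+2\sigma(T+2)}$. We have $\|z(t)\|_{H^s(S)}\leq C|z|_{t'}$ for all $t'\in[t,t+\ell]$. Therefore
\[
\|z(t)\|^2_{H^s(S)}\leq Ce^{T-2k(t-T-2)}\leq Ce^{-kt}\qquad\text{for }t\geq4T.
\]
Given a large $t$, we choose $k=(t/4C_1)^{1/n}$ and obtain
\[
\|z(t)\|_{H^s(S)}\leq C\exp\bigl(-ct^{1+1/n}\bigr).
\]
By \eqref{theta}, $1+1/n>\pi/(2\theta)$. So Lemma~\ref{PL} gives $z=0$.

Thus $y$ has period $2\pi i$. It defines a bounded holomorphic function of $\rho=e^{-t}$ in a punctured disc, and the singularity at $\rho=0$ is removable. The system is invariant under $\rho\mapsto-\rho$, so the same argument applies to $\rho<0$. The two holomorphic functions have the same Taylor series and therefore coincide.

The radius of the disc and the bound are determined by the proof of Proposition~\ref{sector} for one fixed $N$ satisfying \eqref{N}. They depend only on the system, $U_0$, $\rho_0$ and $C_N$. Since $C_N$ is controlled by finitely many derivatives of $U$, the uniformity follows. \qed

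\section{Regularity of smooth spacetimes}

\begin{proof}[Proof of Theorem~\ref{main}]
By invariance under the flow of $K$, it suffices to verify the hypothesis of Lemma~\ref{lines} at a point $x_0\in S$. We take $L_0=\Gamma\pa_r$ in the coordinates \eqref{GNC}. Let $\chi$ be a cutoff function on $S$, supported in a chart and equal to $1$ near $x_0$. For $\xi\in\R^{n+1}$ with $|\xi|\leq1$, put
\[
L^\xi=\Gamma\pa_r+\chi\,(\xi^0K+\xi^i\pa_i).
\]
Then $g(L^\xi,K)=\Gamma$. Every vector of $TM|_\cH$ close to $L_0$ is obtained from some $L^\xi(x)$ by a short flow along $K$ and multiplication by a factor close to $1$.

By Proposition~\ref{reduction}, the corresponding sections $U^\xi$ solve the same Fuchsian system and have the same $U_0$. They depend smoothly on $\xi$, so they are bounded in $C^\infty$ on a fixed collar. By Theorem~\ref{fuchs}, the components of $R$ and $\cF$ in the frames $(e_a)$ are holomorphic and uniformly bounded in a fixed disc $|\rho|<\delta$.

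The components in the parallel frame $(\pa_\rho,E_i,E_-)$ differ from these by integer powers of $\rho$. They are smooth at $\rho=0$, so they have no poles. By the maximum principle they are uniformly bounded. Lemma~\ref{lines} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{static}]
In the coordinates \eqref{GNC}, the terms of $K^\flat\wedge dK^\flat$ which contain both $dr$ and $dv$ are
\[
r^2\,dr\wedge(dF-Fh)\wedge dv+O(r^3).
\]
So $dF=Fh$ on $S$. By assumption $F\not\equiv0$, and hence $F$ vanishes nowhere. The function $\Gamma=1/|F|$ then gives $Z=0$ and $A=\pm1$. Thus $\cH$ is admissible, with $Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{axi}]
Let $Y_1,\dots,Y_{n-1}$ be the symmetries. By \eqref{Yinv}, $\bar Y_1,\dots,\bar Y_{n-1}$ and $Z$ are commuting Killing fields of $(S,\gamma)$. The closure of the group they generate is a torus which acts effectively on $S$, and so it has a free orbit. Since $S$ is not a torus, this group has dimension at most $n-1$. Hence $Z=\bar Y$ for a constant linear combination $Y$ of the $Y_i$, and $\cH$ is admissible.

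In the particular case stated, $S^2$ carries no Ricci-flat metric, so $A<0$ by Lemma~\ref{sign}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}]
In the atlas of Theorem~\ref{main} the exponential map is analytic. So is $K$, since it restricts to a Jacobi field on each geodesic. On $\{v=0\}$ the Gaussian null coordinates are given by $(r,x)\mapsto\exp_x(rL)$, for a smooth null field $L$ along $S$. This map and its first derivatives are holomorphic in $r$ in a disc, whose radius can be taken independent of $x$ by compactness. So the components of $g$ and $\cF$ are holomorphic in $r$ in a fixed disc.
\end{proof}

\end{document}
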